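\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Fr}{\operatorname{Frob}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\Lotimes}{\otimes^{\mathbf L}_A}

\begin{document}

\title{Zeta ratio stabilization from classical invariant theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
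We give a short proof of Wang's theorem on ratios of quadratic Dirichlet
$L$-functions over $\FF_q(t)$, for large fixed $q$. The necessary homological
stability is proved along the way, using harmonic polynomials. The main term
arises by solving a linear recurrence in the genus. The power saving improves
from $\frac1{84}$ to $\frac1{20}$.
\end{abstract}

\maketitle

\section{Introduction}\label{SEC:intro}

The recipe of \cite{CFKRS,CFZ,AK} predicts averages of ratios of
$L$-functions. For quadratic characters over $\FF_q(t)$, analytic methods treat
ratios with few factors \cite{BFK}. Wang \cite[Theorem~1.1]{Wang} treats any
number of factors once $q$ is large. His proof, the only one we know of, has
three layers:
\begin{itemize}
\item the uniform twisted homological stability theorem of \cite{MPPRW}, which
rests on Borel's work on arithmetic groups and on connectivity theorems for
complexes attached to congruence subgroups;
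\item the Frobenius-equivariance of stabilization, proved in \cite{BDPW} by log
geometry;
\item the passage from stable traces to the recipe \cite[\S3]{Wang}, by
branching rules, skew Howe duality, and estimates for infinite sums of stable
traces.
\end{itemize}
This note replaces each layer by a short direct argument. No result of those
three papers is used.

Let $q$ be an odd prime power, and let $\mathscr P_n$ consist of the monic
square-free polynomials of degree $n$ in $\FF_q[t]$. For $d\in\mathscr P_n$
put $\chi_d(r)=(\frac rd)$ and $L(s,\chi_d)=\sum_r\chi_d(r)\abs r^{-s}$, where
$r$ runs over monic polynomials and $\abs r=q^{\deg r}$. Fix integers
$K,Q\ge0$. The recipe starts from the diagonal series
\begin{equation}\label{EQN:diagonal}
\mathsf F(\bm s)=\sum_{r_1\cdots r_{K+Q}=\square}
\frac{\mu(r_{K+1})\cdots\mu(r_{K+Q})}
{\abs{r_1}^{s_1}\cdots\abs{r_{K+Q}}^{s_{K+Q}}}
\prod_{P\mid r_1\cdots r_{K+Q}}(1+\abs P^{-1})^{-1},
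\end{equation}
continued meromorphically from the region $\operatorname{Re}s_i>1$. Here the
$r_i$ are monic and $P$ is prime. For $S\subseteq\{1,\dots,K\}$, obtain
$\bm s^S$ from $\bm s$ by changing $s_i$ to $1-s_i$ for $i\in S$. For odd $n$,
the predicted main term is
\begin{equation}\label{EQN:recipe}
\mathsf{RR}_L(\bm s;n)=(q^n-q^{n-1})\sum_{S\subseteq\{1,\dots,K\}}
\mathsf F(\bm s^S)\prod_{i\in S}q^{(n-1)(1/2-s_i)}.
\end{equation}

\begin{theorem}\label{THM:main}
Let $0<\delta\le\frac1{100(2K+2Q+1)}$, and let $q\ge2^{1/\delta}$ be odd.
Suppose that $\abs{\operatorname{Re}s_i-\frac12}<\delta$ for $i\le K$, and that
$\operatorname{Re}s_i>\frac12+q^{-\delta}$ for $i>K$. Then for all odd
$n\ge1$, the function $\mathsf{RR}_L(\bm s;n)$ is holomorphic in this region,
and
\[
\biggl\lvert\sum_{d\in\mathscr P_n}
\frac{L(s_1,\chi_d)\cdots L(s_K,\chi_d)}
{L(s_{K+1},\chi_d)\cdots L(s_{K+Q},\chi_d)}
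-\mathsf{RR}_L(\bm s;n)\biggr\rvert
\le q^{O_{K,Q}(1)}q^{(1-1/20)n}.
\]
\end{theorem}

This contains \cite[Theorem~1.1]{Wang}, where
$\delta=\max(576,2016(K+Q))^{-1}$, $q\ge2^{12}2^{1/\delta}$, $n\ge2Q+1$, and
the saving is $\frac1{84}$. Wang reaches his theorem through a conditional
statement about general families, which we neither need nor reprove.

Two observations shorten the proof.
\begin{enumerate}
\item Stability follows from the exactness of a complex of polynomial
invariants. On harmonic polynomials, that complex is contracted by setting one
vector equal to zero.
\item In each stable homological degree, the functional equation forces one and
the same linear recurrence in the genus. Applying the recurrence removes the
stable traces, so they never have to be computed, bounded, or summed.
\end{enumerate}

The general plan of combining stability with Deligne's bounds and an
exponential Betti bound is that of \cite{BDPW,Wang}. Multiplication by a Weyl
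denominator comes from \cite{Sawin,Wang}. Further debts are recorded in
Remark~\ref{RMK:credit}. Our outside inputs are classical: the standard cell
complex for braid groups, the first fundamental theorem for $\Sp$, and the
basic theorems of \'etale cohomology.

The stability theorem is stated in \S\ref{SEC:framework} and proved in
\S\ref{SEC:analysis}. Theorem~\ref{THM:main} is deduced in
\S\ref{SEC:quadratic}.

\section{Topological framework}\label{SEC:framework}

Let $B_n$ be the braid group, with generators $\sigma_1,\dots,\sigma_{n-1}$
(so $B_0=B_1=1$). Give $U_n=\CC e_1\oplus\dots\oplus\CC e_n$ the alternating
form with $\pair{e_i}{e_j}=1$ for $i<j$, and the functional $\varphi$ with
$\varphi(e_i)=1$. The form is nondegenerate when $n$ is even. Put
$\alpha_i=e_i-e_{i+1}$. The Burau representation at $-1$ is
\[
\sigma_iu=u+\pair{\alpha_i}{u}\alpha_i.
\]
It preserves the form and $\varphi$. Note that $\sigma_ie_{i+1}=e_i$, and that
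$\sigma_i$ fixes $e_j$ for $j\ne i,i+1$.

Let $V_n=\ker\varphi$. Its basis $\alpha_1,\dots,\alpha_{n-1}$ satisfies
$\pair{\alpha_i}{\alpha_{i+1}}=1$, and $\pair{\alpha_i}{\alpha_j}=0$ for
$\abs{i-j}>1$. By the Picard--Lefschetz formula, $V_n$ is the monodromy
representation on $H_1\cong H^1_c$ of the double cover of $\CC$ branched at
$n$ points.

For $\bm c\in\ZZ_{\ge0}^l$, write
$\Sym^{\bm c}V=\Sym^{c_1}V\otimes\dots\otimes\Sym^{c_l}V$.

\begin{theorem}\label{THM:stability}
Let $k,l\ge0$ and $\bm c\in\ZZ_{\ge0}^l$. For odd $n\ge l+4k+4$, the natural map
\[
H_k(B_n,\Sym^{\bm c}V_n)\to H_k(B_{n+2},\Sym^{\bm c}V_{n+2})
\]
is an isomorphism.
\end{theorem}

\begin{remark}\label{RMK:credit}
This is a variant of \cite[Theorem~1.4]{MPPRW}, which treats irreducible
symplectic coefficients and, in its current version, has slope $\frac1{17}$
where we have $\frac14$. That paper transfers stability to $B_n$ from its
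arithmetic quotient. Our induction follows the same principle, with polynomial
invariants in place of the homology of the quotient. Koszul complexes built
from degree-zero homology go back to \cite{EVW}, and the shuffle algebra
formalism is from \cite{ETW}. Ranges deduced from $H_0$ alone, as in
\cite{ES,Ma}, have slope about $1/N$ if $H_0$ stabilizes at $N$; we need a
slope independent of $l$. The varieties $X_s$ below are analogues of the
algebraic arc complexes of \cite{SW,MPPRW}. The harmonic decomposition is
classical; cf.~\cite{KV}.
\end{remark}

We treat all $\bm c$ together, through the ring $M_n=\CC[U_n^l]$ of polynomial
functions of $l$ vectors $u_1,\dots,u_l\in U_n$. Grouping coordinates along
$e_1,\dots,e_n$ gives $M_n=M_1^{\otimes n}$, and $\sigma_i$ acts by a fixed
operator on factors $i$ and $i+1$. The \emph{quantum shuffle algebra} is
$A=\bigoplus_{n\ge0}M_n$, with the associative product
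\[
f\star f'=\sum_\pi\operatorname{sgn}(\pi)\,\widetilde\pi(f\otimes f')
\qquad(f\in M_a,\ f'\in M_b).
\]
Here $\pi$ runs over $(a,b)$-shuffles, and $\widetilde\pi\in B_{a+b}$ is the
lift of a reduced word for $\pi$. For $a=1$ these lifts are
$\sigma_i\cdots\sigma_2\sigma_1$, with $0\le i\le b$. We give $M_n$
\emph{weight} $n$. In any complex, a term of weight $n$ and homological degree
$j$ is said to have \emph{codegree} $n-j$.

We use the Fox--Neuwirth--Salvetti complex in the following form
\cite{Sal,DS,ETW}. The weight $n$ part
\begin{equation}\label{EQN:bar}
\bigoplus_{n_1+\dots+n_j=n,\ n_i\ge1}M_{n_1}\otimes\dots\otimes M_{n_j}
\end{equation}
of the bar complex of $A$, graded by codegree, is the cellular cochain complex
of a $K(B_n,1)$ with coefficients in $M_n$. For $n\ge1$ there are $2^{n-1}$
cells, one for each composition of $n$. Those with $n_j=1$ form the
corresponding subcomplex for $B_{n-1}$.

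\section{Topological analysis}\label{SEC:analysis}

We first describe the invariants of $B_a$ on $M_m$, for $1\le a\le m$. Let
$h=\lfloor m/2\rfloor$, $W=U_{2h}$, and $G=\Sp(W)$. Put $w_i=e_i$ for
$i\le2h$, and define $w_{2h+1}\in W$ by $\pair{u}{w_{2h+1}}=\varphi(u)$. Then
$\pair{w_i}{w_j}=1$ for all $i<j$. If $m$ is even, then $U_m=W$. If $m$ is odd,
then $e_i\mapsto(w_i,1)$ identifies $U_m$ with $W\oplus\CC$, the form being
pulled back from $W$. In both cases $G$ acts on $U_m$, hence on $M_m$, and
$\sigma_i$ acts as the transvection in $G$ along $\alpha_i=w_i-w_{i+1}$.
Define affine schemes
\[
X_s=\{(v_1,\dots,v_s)\in W^s:\pair{v_i}{v_j}=1\text{ for all }i<j\}.
\]

\begin{lemma}[Invariants as equivariant maps]\label{LEM:transfer}
Let $1\le a\le m$ and $s=2h+1-a$. Evaluation at
$\bm w=(w_{a+1},\dots,w_{2h+1})$ is an isomorphism
$(\CC[X_s]\otimes M_m)^G\to M_m^{B_a}$.
\end{lemma}

\begin{proof}
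At a point of $X_s$, any even number of the $v_i$ have invertible Gram matrix.
So $v_1,\dots,v_{j-1}$ are independent for each $j\le s$, and the equations
$\pair{v_i}{v_j}=1$ for $i<j$ have independent differentials in $v_j$. Thus
$X_s$ is smooth. By Witt's theorem, the independent tuples form one $G$-orbit.
It contains $\bm w$, since $w_2,\dots,w_{2h+1}$ are independent. If $s$ is
even, this orbit is all of $X_s$. If $s$ is odd, the fibers of
$X_s\to X_{s-1}$ are affine spaces of dimension $2h-s+1\ge2$, each containing
just one dependent tuple. In either case regular functions on the orbit extend
uniquely to $X_s$. Hence $(\CC[X_s]\otimes M_m)^G=M_m^H$, where $H$ is the
stabilizer of $\bm w$.

It remains to see that the image of $B_a$ is Zariski dense in $H$. The group
$H$ is a symplectic group or the stabilizer of a vector in one, so it is
connected. Its Lie algebra is
$\Sym^2(\bm w^\perp)\subseteq\Sym^2W=\mathfrak{sp}(W)$, and $\bm w^\perp$ has
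basis $\alpha_1,\dots,\alpha_{a-1}$. The Lie algebra of the closure of $B_a$
contains each $\alpha_i^2$ with $i<a$. These generate $\Sym^2(\bm w^\perp)$,
because $[\alpha_i\alpha_j,\alpha_{j+1}^2]$ is a nonzero multiple of
$\alpha_i\alpha_{j+1}$ for $i\le j$.
\end{proof}

Write $I_m=M_m^{B_m}$.

\begin{lemma}[Degree zero]\label{LEM:degree-zero}
Restriction $I_n\to I_{n-1}$ is bijective for $n>l$.
\end{lemma}

\begin{proof}
It suffices to show that for $m\ge l$, the ring $I_m$ is freely generated by
the functions $\varphi(u_i)$ and $\pair{u_i}{u_j}$, $i<j$. This is trivial for
$m=0$. Otherwise, Lemma~\ref{LEM:transfer} with $a=m$ gives
$I_m\cong\CC[W^l]^G\otimes\CC[\CC^l]$ for odd $m$, and
$I_m\cong\CC[W^{l+1}]^G$ for even $m$, the extra vector being evaluated at
$w_{2h+1}$. The first fundamental theorem \cite[Chapter~VI]{Weyl} says that the
$G$-invariants of vectors in $W$ are generated by their pairings. This yields
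the stated generators. They are algebraically independent, since at most $2h+1$
vectors occur, and every alternating matrix of size at most $2h+1$ is a Gram
matrix in $W$.
\end{proof}

Let $C(m)$ be the complex with $C^p(m)=M_m^{B_{m-p}}$ for $0\le p\le m$, and
differential
\[
\partial=\sum_{i=0}^p(-1)^i\sigma_{a+i-1}\cdots\sigma_{a+1}\sigma_a
\qquad(a=m-p\ge1).
\]
In other words, $\partial$ is the composite
\begin{equation}\label{EQN:koszul}
I_a\otimes M_p\subseteq I_{a-1}\otimes M_1\otimes M_p
\xrightarrow{\ 1\otimes\star\ }I_{a-1}\otimes M_{p+1}.
\end{equation}
Its square is zero, because the product $M_1\otimes M_1\to M_2$ is
$1-\sigma_1$, which kills $I_2$. The next lemma is the main point; its range
does not depend on $l$.

\begin{lemma}[Exactness]\label{LEM:exactness}
If $m\ge1$ and $H^p(C(m))\ne0$, then $p\ge2$ and $m\le2p$.
\end{lemma}

\begin{proof}
On $C^0$ the differential is an inclusion, which is bijective if $m=1$. If
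$m\ge2$, the differential on $C^1$ is $1-\sigma_{m-1}$, with kernel $C^0$.
So $H^0=H^1=0$.

Now let $p\ge2$ and $m>2p$. Put $a=m-p$ and $s=2h+1-a$. Then $p\le s\le h$.
The braid $\sigma_{a+i-1}\cdots\sigma_a$ takes $(w_{a+1},\dots,w_{2h+1})$ to
$(w_a,\dots,\widehat{w}_{a+i},\dots,w_{2h+1})$. By Lemma~\ref{LEM:transfer},
the sequence $C^{p-1}\to C^p\to C^{p+1}$ is therefore obtained by applying the
exact functor $(-\otimes M_m)^G$ to
\begin{equation}\label{EQN:polynomial-cochains}
\CC[X_{s-1}]\xrightarrow{\partial}\CC[X_s]\xrightarrow{\partial}\CC[X_{s+1}].
\end{equation}
The second map here is
\begin{equation}\label{EQN:faces}
(\partial f)(v_0,\dots,v_s)
=\sum_{i=0}^p(-1)^if(v_0,\dots,\widehat v_i,\dots,v_s),
\end{equation}
and the first is the same with $(p-1,s-1)$ in place of $(p,s)$. We show that
\eqref{EQN:polynomial-cochains} is exact.

Let $b\le h+1$. We claim that the $\binom b2$ quadrics
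$\omega_{ij}=\pair{v_i}{v_j}$ form a regular sequence in $\CC[W^b]$. Indeed,
the tuples spanning an isotropic subspace of dimension $r=b-t$ have codimension
\[
t(2h-r)+\binom r2=\binom b2+t\Bigl(2(h-r)-\frac{t-1}2\Bigr)\ge\binom b2,
\]
as $h-r\ge t-1$. It follows that the top-degree forms of the elements of the
ideal $(\omega_{ij}-1)$ span the ideal $(\omega_{ij})$.

In symplectic coordinates, let $\Delta_{ij}$ be the $G$-invariant operator
obtained from $\omega_{ij}$ by replacing each variable with its partial
derivative. Let $\mathcal H_b=\bigcap\ker\Delta_{ij}\subseteq\CC[W^b]$ be the
space of \emph{harmonic} polynomials. For the Fischer inner product,
$\Delta_{ij}$ is adjoint to multiplication by $\omega_{ij}$, so
$\CC[W^b]=\mathcal H_b\oplus(\omega_{ij})$. By induction on degree, also
$\CC[W^b]=\mathcal H_b\oplus(\omega_{ij}-1)$. That is, restriction
$\mathcal H_b\to\CC[X_b]$ is bijective.

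Formula \eqref{EQN:faces} preserves harmonicity, so we may replace
\eqref{EQN:polynomial-cochains} by
$\mathcal H_{s-1}\to\mathcal H_s\to\mathcal H_{s+1}$. The operator $\kappa$
that sets the first vector equal to $0$ preserves harmonicity too, and
\eqref{EQN:faces} gives $\kappa\partial+\partial\kappa=1$ on $\mathcal H_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:stability}]
Let $E=\CC[\epsilon]/(\epsilon^2)$, with $\epsilon$ of weight $1$. It is an
$A$-module through the algebra map that sends $f\in M_1$ to $f(0)\epsilon$ and
kills $M_n$ for $n\ge2$. Let $R^k_n$ be the homology of $\CC\Lotimes E$ in
weight $n$ and codegree $k$; it vanishes for $k<0$. By \eqref{EQN:bar}, the
weight $n$ part of the bar complex for $\CC\Lotimes E$ is the mapping fiber of
restriction from $(B_n,M_n)$ to $(B_{n-1},M_{n-1})$. So we have exact sequences
\begin{equation}\label{EQN:relative}
R^k_n\to H^k(B_n,M_n)\to H^k(B_{n-1},M_{n-1})\to R^{k+1}_n.
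\end{equation}
We prove by induction on $k$ that
\begin{equation}\label{EQN:vanishing}
R^k_n=0\qquad\text{for }n>l+4k.
\end{equation}

The maps \eqref{EQN:koszul} define a complex $P$ of free right $A$-modules,
with $I_a\otimes A$ in homological degree $a$. The weight $n$ part of
$P\Lotimes E=P\otimes_AE$ is the restriction map $I_n\to I_{n-1}\epsilon$,
which is acyclic by Lemma~\ref{LEM:degree-zero}.

Filter $P$ by its subcomplexes $P^{\ge m}$ of weight at least $m$. Then
$P^{\ge m}/P^{\ge m+1}$ is $C(m)$, with $C^p(m)$ in codegree $p$, and with
positive weights of $A$ acting by zero. Since $C(0)=\CC$, the group $R^k_n$ is
isomorphic to the homology of $P^{\ge1}\Lotimes E$ in weight $n$ and codegree
$k+1$. By the filtration and the K\"unneth formula, this vanishes provided that
\[
H^p(C(m))\otimes R^{k+1-p}_{n-m}=0
\qquad\text{for all }p\text{ and all }1\le m\le n.
\]
If the first factor is nonzero, then $p\ge2$ and $m\le2p\le4(p-1)$, by
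Lemma~\ref{LEM:exactness}. Then $k+1-p<k$ and $n-m>l+4(k+1-p)$, so the second
factor vanishes by induction. This proves \eqref{EQN:vanishing}.

The multidegree $\bm c$ part of $M_n$ is dual to $\Sym^{\bm c}U_n$. Thus
\eqref{EQN:relative} and \eqref{EQN:vanishing} prove the theorem with $U$ in
place of $V$. Finally, the sequence $0\to V_n\to U_n\to\CC\to0$ filters
$\Sym^{\bm c}U_n$, compatibly with stabilization. The first piece is
$\Sym^{\bm c}V_n$, and the others are sums of modules $\Sym^{\bm c'}V_n$ with
$\bm c'\in\ZZ_{\ge0}^l$ and $\sum c'_i<\sum c_i$. For odd $n$, the invariant
vector $e_1-e_2+\dots+e_n$ splits the sequence, so taking homology commutes
with taking graded pieces. The theorem follows by induction on $\sum c_i$.
\end{proof}

\section{The quadratic case}\label{SEC:quadratic}

From now on $n=2g+1$, and implied constants depend only on $K$ and $Q$. Fix an
isomorphism $\overline\QQ_2\cong\CC$. Let $\Conf_n$ be the $\ZZ[1/2]$-scheme of
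monic polynomials $d$ of degree $n$ with invertible discriminant. Let $\VV_n$
be the lisse $\overline\QQ_2$-sheaf on $\Conf_n$ formed by $H^1_c$ of the
affine curves $z^2=-d(t)$. Over $\CC$ it corresponds to $V_n$. Over $\FF_q$,
the twist $\VV_n(\frac12)$ is symplectic of rank $2g$ and pure of weight $0$.
Quadratic reciprocity gives $\chi_d(r)=(\frac{-d}r)$, whence
\begin{equation}\label{EQN:determinant}
L(s,\chi_d)=\det\bigl(1-q^{1/2-s}\Fr_q\mid\VV_n(\tfrac12)_d\bigr).
\end{equation}

\subsection{Frobenius traces}

For a lisse sheaf $\mathcal L$ on $\Conf_n$, write
$H_k(\mathcal L)=R^{2n-k}\pi_!\mathcal L(n)$, where $\pi$ denotes the structure
map. We use the same notation over $\FF_q$ and over $\CC$. In the latter case
this is the homology of $B_n$, by Poincar\'e duality and Artin's comparison
theorem.

Recall that for a lisse $2$-adic sheaf on the complement of a relative normal
crossings divisor in a smooth proper $\ZZ[1/2]$-scheme, all the sheaves
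$R^i\pi_!$ are lisse. (Tameness is automatic, as the base has generic
characteristic zero; see \cite[\S4.7]{Katz}.) This applies to the ordered
configuration space, which is
$\mathbb A^1\times\mathbb G_m\times\mathcal M_{0,n+1}$ for $n\ge2$, and is
finite \'etale over $\Conf_n$. Passing to a direct summand, we see that
$H_k(\mathcal L)$ is lisse on $\operatorname{Spec}\ZZ[1/2]$.

\begin{lemma}[Algebraic stabilization]\label{LEM:galois}
If $\bm c\in\ZZ_{\ge0}^l$ and $n\ge l+4k+4$, then
$H_k(\Sym^{\bm c}\VV_n)\cong H_k(\Sym^{\bm c}\VV_{n+2})$ as sheaves on
$\operatorname{Spec}\ZZ[1/2]$.
\end{lemma}

\begin{proof}
Let $Y\subseteq\Conf_n\times\mathbb A^1$ be the open set of pairs $(d,\tau)$
with $d(t)$ coprime to $1+\tau^2t^2$. Let $\WW$ be the constructible sheaf on
$Y$ formed by $H^1_c$ of the curves $z^2=-d(t)(1+\tau^2t^2)$. On
$\{\tau=0\}=\Conf_n$ it is $\VV_n$. On $Y^\circ=\{\tau\ne0\}$ it is
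$f^*\VV_{n+2}$, where $f(d,\tau)=d(t)(t^2+\tau^{-2})$. With coefficients in
$\Sym^{\bm c}$ of these sheaves, and with $H^i_c$ standing for $R^i\pi_!$,
consider
\[
H^i_c(\Conf_n)\to H^{i+1}_c(Y^\circ)
\xrightarrow{\ \cup[\tau]\ }H^{i+2}_c(Y^\circ)(1)
\xrightarrow{\ f_*\ }H^{i+4}_c(\Conf_{n+2})(2).
\]
The first arrow is the excision boundary, the second is cup product with the
Kummer class of $\tau$, and the third is the Gysin map for a morphism between
smooth schemes. For $i=2n-k$, twisting by $(n)$ gives a morphism between the
two lisse sheaves in the statement. It suffices to show that it is bijective
over $\CC$.

Let $\mathbb D$ be the open unit disc, and let $N\subseteq\Conf_n(\CC)$ consist
of the polynomials with all roots in $\mathbb D$. This open inclusion is a
homotopy equivalence, and $N\times\mathbb D$ is open in $Y(\CC)$. Over
$N\times\mathbb D$, dividing $z$ by $\sqrt{1+\tau^2t^2}$ makes the part
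$\abs t<1$ of the curve independent of $\tau$. Extension by zero from this part
gives a map $\operatorname{pr}_1^*\VV_n\to\WW$. It is the identity at $\tau=0$,
and is the standard inclusion $V_n\subseteq V_{n+2}$ elsewhere.

By naturality, we may compute the first two arrows on $N\times\mathbb D$, using
$\operatorname{pr}_1^*\VV_n$. There they are the identity of $H^i_c(N)$
tensored with
\[
H^0_c(\{0\})\to H^1_c(\mathbb D\smallsetminus0)
\xrightarrow{\ \cup[\tau]\ }H^2_c(\mathbb D\smallsetminus0)(1),
\]
which takes $1$ to the class of a circle and then to that of a point, up to
sign. So our composite is, up to sign, the map on homology given by adjoining
two fixed points outside $\mathbb D$. It is bijective by
Theorem~\ref{THM:stability}.
\end{proof}

Each representation of $\Sp_{2g}$, applied to $\VV_n(\frac12)$, gives a sheaf
$\mathcal L$ on $\Conf_n\otimes\FF_q$. The trace of $\Fr_q$ on
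$H_k(\mathcal L)$ is additive in the representation. By restricting characters
to $\Sp_{2g}$, we get a linear functional $T_{g,k}$ on symmetric functions.
Write $\mathsf e_a$, $\mathsf h_b$, $\mathsf s_\lambda$ for the elementary,
complete, and Schur functions. Let $\Lambda_l$ be the span of the products
$\mathsf h_{c_1}\cdots\mathsf h_{c_l}$, with $c_i\ge0$. By
Lemma~\ref{LEM:galois},
\begin{equation}\label{EQN:stable-trace}
T_{g,k}\vert_{\Lambda_l}\text{ is independent of }g
\text{ for }2g+1\ge l+4k+4.
\end{equation}

Put $x_i=q^{1/2-s_i}$ and $y_j=q^{1/2-s_{K+j}}$. We allow $(\bm x,\bm y)$ to
range over the polydisc
\[
\Omega=\{\abs{x_i}<q^\delta,\ \abs{y_j}<q^{-\gamma}\},
\qquad\gamma=q^{-\delta}.
\]
Applying $T_{g,k}$ coefficientwise, define
\[
Z_{g,k}(\bm x,\bm y)=T_{g,k}\biggl(
\prod_{i=1}^K\sum_{a\ge0}(-x_i)^a\mathsf e_a\cdot
\prod_{j=1}^Q\sum_{b\ge0}y_j^b\mathsf h_b\biggr),
\qquad Z_g=\sum_{k\ge0}(-1)^kZ_{g,k}.
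\]
Each coefficient corresponds to a tensor product $\mathcal L$ of exterior and
symmetric powers of $\VV_n(\frac12)$. By Deligne \cite[3.3.4]{Deligne}, the
eigenvalues on $H_k(\mathcal L)$ have modulus at most $q^{-k/2}$. Comparison
with $\CC$ and the cell count after \eqref{EQN:bar} give
$\sum_k\dim H_k(\mathcal L)\le2^{2g}\operatorname{rank}\mathcal L$. On
$\Omega$, both $1+\abs{x_i}$ and $(1-\abs{y_j})^{-1}$ are at most $2q^\delta$,
because $1-q^{-\gamma}\ge1-e^{-\gamma}\ge\gamma/2$. Since $2\le q^\delta$, for
every real $k_0$ we get
\begin{equation}\label{INEQ:tail}
\sum_{k\ge k_0}\abs{Z_{g,k}}
\le q^{-k_0/2}\,2^{2g}\,
\frac{\prod_i(1+\abs{x_i})^{2g}}{\prod_j(1-\abs{y_j})^{2g}}
\le q^{-k_0/2+2g\delta(2K+2Q+1)}\le q^{-k_0/2+g/50}.
\end{equation}
The same estimate shows that these series converge absolutely on $\Omega$. By
\eqref{EQN:determinant} and the Grothendieck--Lefschetz trace formula,
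$q^nZ_g$ is the sum over $d$ in Theorem~\ref{THM:main}.

\subsection{A recurrence in the genus}

For $S\subseteq\{1,\dots,K\}$ let $x_S=\prod_{i\in S}x_i$, and obtain $\bm x^S$
from $\bm x$ by inverting $x_i$ for $i\in S$. On $\Sp_{2g}$ we have
$\mathsf e_a=\mathsf e_{2g-a}$, so
\begin{equation}\label{EQN:FE}
Z_{g,k}(\bm x,\bm y)=x_S^{2g}Z_{g,k}(\bm x^S,\bm y).
\end{equation}
The Weyl denominator
$D(\bm x)=\prod_{i<j}(x_i-x_j)(1-x_ix_j)\prod_i(1-x_i^2)$ satisfies
$D(\bm x)=(-1)^{\abs S}x_S^{2K}D(\bm x^S)$.

\begin{lemma}[Exact formula in each degree]\label{LEM:exact-formula}
Let $k\ge0$ and $g_k=4k+K+Q+3$. There is $\Psi_k\in\CC[[\bm y]][\bm x]$ such
that for all $g\ge g_k$,
\[
D(\bm x)Z_{g,k}(\bm x,\bm y)
=\sum_S(-1)^{\abs S}x_S^{2g+2K}\Psi_k(\bm x^S,\bm y).
\]
\end{lemma}

\begin{proof}
Write $DZ_{g,k}=\sum_{\bm a}\psi_g(\bm a)\bm x^{\bm a}$, with
$\psi_g(\bm a)\in\CC[[\bm y]]$, and let $\|\bm a\|=\max(0,a_1,\dots,a_K)$.
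By \eqref{EQN:FE}, $\psi_g$ changes sign under each reflection
$a_i\mapsto2g+2K-a_i$. In particular, $\psi_g(\bm a)=0$ if some $a_i=g+K$.

The dual Cauchy identity reads
\[
\prod_{i<j}(x_i-x_j)\prod_{i=1}^K\sum_{a\ge0}(-x_i)^a\mathsf e_a
=\sum_{\lambda_1\le K}(-1)^{\abs\lambda}\mathsf s_\lambda
\det\bigl(x_i^{\lambda'_j+K-j}\bigr)_{1\le i,j\le K}.
\]
Its $\bm x^{\bm a}$ coefficient involves only partitions $\lambda$ with at most
$\|\bm a\|$ parts, so lies in $\Lambda_{\|\bm a\|}$ by the Jacobi--Trudi
formula. This remains true after multiplication by the other factors of $D$,
which can only raise exponents. Hence each coefficient of $\psi_g(\bm a)$ is
the value of $T_{g,k}$ at an element of $\Lambda_{\|\bm a\|+Q}$ that does not
depend on $g$.

If $g\ge g_k$ and $\|\bm a\|\le g+K$, then $2g+1\ge\|\bm a\|+Q+4k+4$. By
\eqref{EQN:stable-trace}, $\psi_g(\bm a)$ takes a common value $\psi(\bm a)$
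for all such $g$. If $\|\bm a\|\ge g_k+K$, then the choice $g=\|\bm a\|-K$
shows that $\psi(\bm a)=0$. Thus $\Psi_k=\sum_{\bm a}\psi(\bm a)\bm x^{\bm a}$
is a polynomial in $\bm x$. For every $g\ge g_k$, it is the part of $DZ_{g,k}$
in which all exponents $a_i$ are less than $g+K$. The reflections supply the
remaining terms.
\end{proof}

\subsection{Proof of Theorem~\ref{THM:main}}

Put
\[
Z(u;\bm x,\bm y)=\sum_{g\ge0}Z_gu^g,\qquad
\Pi(u)=\prod_S(1-x_S^2u),\qquad
B(u)=\Pi(u)Z(u;\bm x,\bm y)=\sum_{g\ge0}b_gu^g.
\]
By Lemma~\ref{LEM:exact-formula}, homological degree $k$ contributes nothing to
$b_g$ once $g\ge g_k+2^K$. So only degrees $k\ge g/4-O(1)$ contribute. The
coefficients of $\Pi$ are at most $q^{O(1)}$ in modulus, so \eqref{INEQ:tail}
gives, uniformly on $\Omega$,
\begin{equation}\label{INEQ:numerator}
\abs{b_g}\le q^{O(1)}q^{-g/8+g/50}=q^{O(1)}q^{-0.105g}.
\end{equation}
Thus $B$ is holomorphic on $\{\abs u<q^{0.105}\}\times\Omega$, and $Z=B/\Pi$
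continues meromorphically to that domain.

We next identify the residue at $u=1$. The function
\[
\rho(\bm x,\bm y)=B(1)\prod_{S\ne\emptyset}(1-x_S^2)^{-1}
\]
is meromorphic on $\Omega$, and equals $\lim_{g\to\infty}Z_g$ when all
$\abs{x_i}<1$. For monic $r$, Euler products give
\[
\sum_{m\ge0}T^m\sum_{d\in\mathscr P_m}\Bigl(\frac rd\Bigr)
=\frac{1-qT^2}{\prod_{P\mid r}(1-T^{2\deg P})}
\sum_{f\text{ monic}}\Bigl(\frac rf\Bigr)T^{\deg f}.
\]
The last sum is a polynomial if $r$ is not a square, and is
$(1-qT)^{-1}\prod_{P\mid r}(1-T^{\deg P})$ if it is. Therefore
\[
\lim_{n\to\infty}q^{-n}\sum_{d\in\mathscr P_n}\chi_d(r)
=\mathbf 1_{r=\square}\,(1-q^{-1})\prod_{P\mid r}(1+\abs P^{-1})^{-1}.
\]
When all $\operatorname{Re}s_i>1$, dominated convergence now gives
$\rho(\bm x,\bm y)=(1-q^{-1})\mathsf F(\bm s)$. This continues
\eqref{EQN:diagonal} meromorphically to $\Omega$.

Finally, let $\bm s$ be as in the theorem, so that
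$q^{-\delta}<\abs{x_i}<q^\delta$. Assume first that the numbers $x_S^2$ are
distinct. The poles of $Z$ in $u$ are then simple, lie among the points
$x_S^{-2}$, and have modulus between $q^{-0.01}$ and $q^{0.01}$. By
\eqref{EQN:FE}, we have $Z(u;\bm x,\bm y)=Z(x_S^2u;\bm x^S,\bm y)$. So the
polar part at $x_S^{-2}$ is $\rho(\bm x^S,\bm y)/(1-x_S^2u)$. The residue
theorem gives
\[
Z_g=\sum_Sx_S^{2g}\rho(\bm x^S,\bm y)
+\frac1{2\pi i}\oint_{\abs u=q^{1/10}}\frac{B(u)}{\Pi(u)}\,\frac{du}{u^{g+1}}.
\]
The sum over $S$ is $q^{-n}\mathsf{RR}_L(\bm s;n)$, by \eqref{EQN:recipe}.
On the contour, $\abs{B(u)}\le q^{O(1)}$ by \eqref{INEQ:numerator}, and each
factor of $\Pi(u)$ has modulus at least $3^{0.09}-1>\frac1{10}$. So the
integral is at most $q^{O(1)}q^{-g/10}=q^{O(1)}q^{-n/20}$ in modulus.

Both $Z_g$ and the integral are holomorphic throughout the region of the
theorem. Hence so is $\mathsf{RR}_L(\bm s;n)$, and the estimate extends by
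continuity to the points where some of the $x_S^2$ coincide. \qed

\end{document}
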